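\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CP}{\mathcal P}
\newcommand{\CR}{\mathcal R}
\newcommand{\CU}{\mathcal U}
\newcommand{\CV}{\mathcal V}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{odd}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title[Mapping class groups and character varieties]{On the irreducibility of mapping class group representations on $\SU(2)$-character varieties}
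\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{mapping class groups, character varieties, unitary representations}
\subjclass[2020]{Primary 57K20; Secondary 22D10, 37A30, 46L10}

\begin{abstract}
For a closed surface of genus at least two, the representation of the mapping class group on the $L^2$-space of the $\SU(2)$-character variety is the sum of the trivial representation and two inequivalent irreducible ones. This settles the $\SU(2)$ case of a problem of Goldman. The same holds for surfaces of positive genus with generic boundary holonomies.
\end{abstract}
\maketitle

\section{Introduction}

Let $S$ be a compact oriented surface and $G$ a compact Lie group. The homomorphisms $\pi_1(S)\to G$, taken up to conjugacy and with prescribed conjugacy classes along the boundary, form the character variety $X$. The symplectic form of Atiyah--Bott and Goldman \cite{AB,G84} gives $X$ a finite measure. The mapping class group $\Gamma$ preserves this measure, and therefore acts unitarily on $L^2(X)$.

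In \cite[\S2]{G06}, Goldman asked for the decomposition of this representation into irreducibles. For the closed torus and $G=\mathrm U(1)$, Fourier series turn it into a permutation representation and answer the question. For $G=\SU(2)$ there is also a natural family of functions permuted by $\Gamma$, the traces of multicurves. These are not orthogonal, and the Fourier argument does not carry over. This paper solves the problem for $\SU(2)$. We first recall what was known.

Goldman \cite{G97} proved that the action is ergodic when $G=\SU(2)$; a second proof is in \cite{GX}. Pickrell and Xia \cite{PX1,PX2} extended ergodicity to other compact connected groups. Applied to $G\times G$, these results give weak mixing, so the constants form the only non-zero finite-dimensional subrepresentation \cite{G06}. Later work refined the dynamics: Previte and Xia \cite{PrX} studied dense orbits, Funar and March\'e \cite{FM} proved that the Johnson kernel is already ergodic, and Cantat, Dupont and Martin-Baillon \cite{CDM} classified stationary measures for the one-holed torus and the four-holed sphere. On the algebraic side, Charles and March\'e \cite{CM} expanded traces of multicurves in Fourier series along the twist flows. To our knowledge, no infinite-dimensional irreducible constituent of $L^2(X)$ has been identified when $\chi(S)<0$ and $G=\SU(2)$.

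The proofs of ergodicity use commuting Dehn twists, and these alone do not determine the commutant. If the holonomy of a curve has angle $\theta$, the twist about it acts on the $k$-th Fourier mode as $e^{ik\theta}$. It cannot distinguish $(k,\theta)$ from $(k',\theta')$ when $k\theta\equiv k'\theta'$. On the closed torus this ambiguity is real and produces infinite multiplicities.

Our strategy comes from Bikram, Mukherjee, Ricard and Wang \cite{BMRW}, who studied factoriality of $q$-Araki--Woods algebras in a situation where abelian subalgebras were no longer of use. They obtained a rank-one operator as a limit of products of non-commuting operators, and so reduced the computation of a commutant to the cyclicity of one vector \cite[Lemmas 3.12 and 4.1]{BMRW}. We take over this scheme, with products of spectral projections of two intersecting Dehn twists in place of their Wick products.

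Both steps need new arguments here. The rank-one operators come from Lemma \ref{gap}: a function of the trace of one curve, whose spectral measure for the twist about a dual curve misses an arc, is a polynomial. Cyclicity is proved by cutting the surface down to one-holed tori and four-holed spheres.

To state the result, let $\Lambda$ be the finite group of sign changes of representations. Let $\CH^\ev$ be the space of $\Lambda$-invariant functions of mean zero, and $\CH^\od$ the orthogonal complement of all $\Lambda$-invariant functions.

\medskip
\noindent\textbf{Theorem.} Let $G=\SU(2)$. Suppose that $S$ is closed of genus at least $2$, or has positive genus and non-empty boundary with generic holonomies (see \S\ref{setup}). Then:
\begin{enumerate}
\item $L^2(X)=\C\oplus\CH^\ev\oplus\CH^\od$, and the three summands are irreducible and pairwise inequivalent representations of $\Gamma$;
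\item the functions $1$, $\tr\rho(\gamma)$ and $(\tr\rho(\gamma))^2$, with $\gamma$ a non-separating simple closed curve, span a dense subspace of $L^2(X)$;
\item the action has exactly three ergodic self-joinings, and $X/\Lambda$ is its only non-trivial proper factor.
\end{enumerate}
For the one-holed torus, any non-central boundary holonomy is allowed.
\medskip

Background is collected in \S\ref{prelim}. The technical work is in \S\ref{tech}, which treats the one-holed torus, then the four-holed sphere, then a handle inside a larger surface. Parts (1) and (2) are proved in \S\ref{irr}, and part (3) in \S\ref{dyn}.

\section{Preliminaries}\label{prelim}

Surfaces are compact, connected and oriented, with negative Euler characteristic. A \emph{curve} is the isotopy class of a simple closed curve that is neither null-homotopic nor parallel to the boundary. A \emph{multicurve} is a finite set of distinct disjoint curves. A \emph{handle} is an essential subsurface homeomorphic to a one-holed torus.

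\subsection{The representation}\label{setup}
The \emph{angle} of $A\in\SU(2)$ is the number $\theta\in[0,\pi]$ with $\tr A=2\cos\theta$. Let $S$ have genus $g$ and $n$ boundary circles, and let $u\in(0,\pi)^n$. We write $X=X(S,u)$ for the space of conjugacy classes of homomorphisms $\rho:\pi_1(S)\to\SU(2)$ with boundary angles $u$, and $\mu$ for its symplectic measure. We call $u$ \emph{generic} if
\[
u_i/\pi\notin\mathbb Q\quad\text{and}\quad u_i+u_j\neq\pi\qquad\text{for all }i,j.
\]
Repeated angles are allowed, and the condition is empty for closed surfaces.

Let $\Gamma$ be the group of mapping classes fixing each boundary circle, and $M$ the von Neumann algebra that it generates on $L^2(X)$. For a curve $\gamma$, let $U_\gamma\in M$ be the unitary of the Dehn twist about $\gamma$, let $\theta_\gamma$ be the angle of $\rho(\gamma)$, and put $f_\gamma=2\cos\theta_\gamma$. For a multicurve $C$, let $\theta_C=(\theta_\gamma)_{\gamma\in C}$, and let $E_C$ be the projection onto the vectors fixed by every $U_\gamma$, $\gamma\in C$.

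The group $\Lambda$ consists of the homomorphisms $\pi_1(S)\to\{\pm1\}$ that are trivial on the boundary circles. It acts on $X$ by multiplication, preserves $\mu$, and is normalized by $\Gamma$. So $\CH^\ev$ and $\CH^\od$ are $\Gamma$-invariant. The non-separating curves form one $\Gamma$-orbit. For such a curve, $f_\gamma\in\CH^\od$ and $f_\gamma^2$ is $\Lambda$-invariant.

\subsection{Cutting along curves}
We use four known facts.

\smallskip
\noindent\textbf{(P1)} \cite{G97,JW,W}. Cut $S$ along a multicurve $C$ into pieces $S_i$. The map $\rho\mapsto(\theta_C,(\rho|_{S_i})_i)$ sends $\mu$ to a constant multiple of $d\theta_C\otimes\bigotimes_i\mu_i$, where $\mu_i$ is the symplectic measure for $S_i$ with the induced boundary angles. The range of $E_C$ consists of the functions that factor through this map. For a pair of pants with angles $a,b,c$, the character variety is a point of mass one if
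\[
|a-b|\leq c\leq\min(a+b,\,2\pi-a-b),
\]
and is empty otherwise. In particular, for a pants decomposition $\CP$, the vector $\theta_\CP$ is uniformly distributed on a convex polytope.

\smallskip
\noindent\textbf{(P2)} \cite{G97}. The action of $\Gamma$ on $X(S,u)$ is ergodic. Together with (P1), this shows that the functions depending only on $\theta_C$ and on the restrictions to some chosen pieces are the fixed vectors of a subgroup of $\Gamma$. The conditional expectation onto them therefore lies in $M$.

\smallskip
\noindent\textbf{(P3)} \cite{CM}. The products $\prod_{\gamma\in C}f_\gamma^{k_\gamma}$, over all multicurves $C$ and exponents $k_\gamma\geq0$, span the algebra generated by the trace functions. By the Stone--Weierstrass theorem, their span is dense in $L^2(X)$.

\smallskip
\noindent\textbf{(P4)} \cite{W}. Let $V_Y(t,v)$ be the total mass of the character variety of a surface $Y$ with boundary angles $t,v_1,\dots,v_m$. There is $c_Y>0$ such that
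\begin{equation}\label{witten}
\int_0^\pi V_Y(t,v)\sin kt\,dt=c_Y\,k^{\chi(Y)}\prod_{i=1}^m\sin kv_i\qquad(k\geq1).
\end{equation}
This is elementary for a pair of pants, and follows in general from (P1). For the one-holed torus, $V$ is a multiple of $\pi-t$. In positive genus, $V>0$ for all boundary angles in $(0,\pi)$.

\subsection{Two model surfaces}\label{models}
The coordinates below are those of \cite{G97}. The formulas follow from the trace relations by completing squares. Put $c_j=4^{-j}\binom{2j}{j}$, the mean of $\cos^{2j}\tau$.

\smallskip
\noindent\emph{The one-holed torus.} Write $X_t$ for its character variety with boundary angle $t\in(0,\pi)$, and $\CH^\ev_t,\CH^\od_t$ for the two subspaces. Let $\alpha,\beta$ be curves meeting once, and put $x=f_\alpha$, $y=f_\beta$, $\kappa=4\cos^2(t/2)<4$. Up to a null set, $X_t$ is $(t/2,\pi-t/2)\times\R/2\pi\Z$ with Lebesgue measure, where
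\begin{equation}\label{torus}
x=2\cos\theta,\qquad y=\sqrt{q(x)}\,\cos\tau,\qquad q(x)=\frac{4(\kappa-x^2)}{4-x^2}.
\end{equation}
The twist about $\alpha$ is $(\theta,\tau)\mapsto(\theta,\tau+\theta)$. Thus $E_\alpha$ averages over $\tau$, and
\begin{equation}\label{moments}
E_\alpha y^{2j}=c_j\,q(x)^j,\qquad E_\alpha y^{2j+1}=0 .
\end{equation}
The roles of $\alpha$ and $\beta$ can be exchanged. All curves lie in one $\Gamma$-orbit.

\smallskip
\noindent\emph{The four-holed sphere.} Let the boundary holonomies satisfy $A_1A_2A_3A_4=1$, and put $a_i=\tr A_i$. The traces $x=\tr A_1A_2$, $y=\tr A_2A_3$, $z=\tr A_1A_3$ belong to curves $\alpha,\beta,\delta$, which represent the three $\Gamma$-orbits of curves. They satisfy
\[
x^2+y^2+z^2+xyz=p_xx+p_yy+p_zz+p_0,
\]
where $p_0$ is a constant and
\[
p_x=a_1a_2+a_3a_4,\qquad p_y=a_1a_4+a_2a_3,\qquad p_z=a_1a_3+a_2a_4 .
\]
Assume that $X$ has positive measure. Up to a null set it is $I\times\R/2\pi\Z$ with Lebesgue measure, for an open interval $I$. Here $x=2\cos\theta$ and $y=m+r\cos\tau$ with $r>0$, where
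\begin{gather*}
m=\frac{2p_y-p_zx}{4-x^2},\qquad r^2=\frac{4D(x)}{(4-x^2)^2},\\
D(x)=(4-x^2)(p_0+p_xx-x^2)+p_y^2+p_z^2-p_yp_zx .
\end{gather*}
The twist about $\alpha$ rotates $\tau$ by $2\theta$. Since $D(\pm2)=(p_y\mp p_z)^2$, expanding $(m+r\cos\tau)^k$ gives
\begin{equation}\label{poles}
E_\alpha y^k=\frac{h_k(x)}{(4-x^2)^k},\qquad \deg h_k\leq2k,\qquad h_k(\pm2)=C_k(p_y\mp p_z)^k,
\end{equation}
with $h_k$ a polynomial and $C_k>0$. These formulas remain valid after any permutation of $x,y,z$.

Finally, define $w_0=x$, $w_1=z$ and, for $k\in\Z$,
\begin{equation}\label{vieta}
w_{k+1}+w_{k-1}+yw_k=\begin{cases}p_z,&k\text{ even},\\ p_x,&k\text{ odd}.\end{cases}
\end{equation}
With a suitable direction of twisting, $w_{k+2}=U_\beta w_k$.

\subsection{Some facts on projections}
The algebra $M$ contains the spectral projections of every $U_\gamma$. With two projections $p,p'$ it contains $p\wedge p'$, the strong limit of $(pp')^k$. If $\CV$ is a closed invariant subspace and $p\in M$ is a projection, then $p$ commutes with the projection onto $\CV$. Hence
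\begin{equation}\label{split}
\ran p\cap\CV^\perp=0\quad\Longrightarrow\quad\ran p\subseteq\CV .
\end{equation}
The next lemma is the argument of \cite[Lemma 4.1]{BMRW}.

\begin{Lemma}\label{crit}
Suppose that $M$ contains the projection $p$ onto $\C\xi$, with $\xi\neq0$. Then $\overline{M\xi}$ is irreducible, and is inequivalent to every subrepresentation of its orthogonal complement.
\end{Lemma}

\begin{proof}
If $B\in M'$, then $B\xi=Bp\xi=pB\xi\in\C\xi$. So $B$ is a scalar on $\overline{M\xi}$, which gives both assertions.
\end{proof}

\section{Technical Analysis}\label{tech}

We construct the rank-one operators in \S\ref{one}, where we also settle the one-holed torus. The other two subsections prepare the induction of \S\ref{irr}.

\subsection{The one-holed torus}\label{one}
The first lemma applies to both model surfaces. When $m=0$, the Fourier coefficients in its proof are the circular harmonics familiar from tomography \cite{Co}.

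\begin{Lemma}\label{gap}
Let $I$ be a bounded open interval, let $m$ and $r>0$ be real-analytic on $I$, and put $w=m(\theta)+r(\theta)\cos\tau$. Let $\ell\in\{1,2\}$, and let $U$ be the unitary of $L^2(I\times\R/2\pi\Z)$ induced by $(\theta,\tau)\mapsto(\theta,\tau+\ell\theta)$. Suppose that $F=\phi(w)$ is in $L^2$ and that its spectral measure for $U$ vanishes on a non-empty open arc $O$. Then $F$ is a polynomial in $w$.
\end{Lemma}

\begin{proof}
Write $F=\sum_kF_k(\theta)e^{ik\tau}$. The operator $U$ multiplies $F_k$ by $e^{ik\ell\theta}$. So $F_k=0$ almost everywhere on the open set
\[
J_k=\{\theta\in I:e^{ik\ell\theta}\in O\}.
\]
We have $\partial_\theta w\,\partial_\tau F=\partial_\tau w\,\partial_\theta F$ in the sense of distributions. This is the chain rule for smooth $\phi$, and follows in general by approximating $\phi$ in $L^2$ of the law of $w$. Taking Fourier coefficients,
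\begin{equation}\label{rec}
r\,(F_{j-1}'-F_{j+1}')=2jm'F_j+r'\big((j-1)F_{j-1}+(j+1)F_{j+1}\big),\qquad j\in\Z .
\end{equation}

Choose $N$ with $2\pi/N$ smaller than the length of $O$. Let $Z$ be the finite set of $\theta\in I$ for which $e^{2i\ell\theta}$ is a root of unity of order at most $N$. If $\theta_0\in I\setminus Z$, then $\theta_0\in J_k$ for arbitrarily large even $k$ and for arbitrarily large odd $k$. Fix an even $k$, an odd $l\geq k+3$, and an open interval $J\subseteq J_k\cap J_l$ containing $\theta_0$.

On $J$, the equations \eqref{rec} with $k<j<l$ form a linear system for $(F_{k+1},\dots,F_{l-1})$. After division by $r$, the matrix in front of the derivatives is tridiagonal, with $0$ on the diagonal, $1$ below it and $-1$ above it. Its size is even, so it is invertible. The system has analytic coefficients, and hence its distributional solutions are analytic. In particular, $F_k$ and $F_{k+1}$ are analytic on $J$.

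Equation \eqref{rec} is a first order linear equation for either of $F_{j\pm1}$ in terms of the other two functions. By induction, every $F_j$ is analytic on $J$. Thus every $F_j$ is analytic on $I\setminus Z$.

For $|j|$ large, $J_j$ meets each of the finitely many components of $I\setminus Z$, and so $F_j=0$. For almost every $\theta$, the function $F(\theta,\cdot)$ is therefore an even trigonometric polynomial. This means that $\phi$ agrees almost everywhere with a polynomial on the interval $(m(\theta)-r(\theta),m(\theta)+r(\theta))$. The intervals belonging to nearby values of $\theta$ overlap and $I$ is connected, so the polynomial does not depend on $\theta$.
\end{proof}

We now work on $X_t$. For $0<s<\pi$, consider the closed sets
\[
Z_s^1=\{e^{i\varphi}:s/2\leq|\varphi|\leq\pi-s/2\},\qquad Z_s^2=\{1\}\cup\{e^{i\varphi}:s\leq\varphi\leq2\pi-s\}.
\]
For $j=1,2$, define
\begin{equation}\label{limit}
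p_s^j=\lim_{k\to\infty}\big(E_\beta\,1_{Z_s^j}(U_\alpha)\big)^k\in M .
\end{equation}
Its range $\CR^j_s(t)$ consists of the functions of $y$ whose spectral measure for $U_\alpha$ is carried by $Z_s^j$.

\begin{Lemma}\label{rank}
The following hold.
\begin{enumerate}
\item[(i)] $\CR^1_s(t)$ consists of odd polynomials in $y$. It is zero if $s>t$, contains $y$ if $s\leq t$, and equals $\C y$ if $s=t$.
\item[(ii)] $\CR^2_s(t)$ equals $\C1$ if $s>t$, contains $y^2$ if $s\leq t$, and equals $\spn\{1,y^2\}$ if $s=t$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{torus}, $y$ has only the modes $\pm1$, and $y^2$ only the modes $0,\pm2$. As $t/2<\theta<\pi-t/2$, this gives the two memberships for $s\leq t$.

By Lemma \ref{gap}, any $F\in\CR_s^j(t)$ is a polynomial in $y$. If its degree is $d\geq1$, then $F_d$ is a non-zero multiple of $q(x)^{d/2}$ and vanishes nowhere. So $e^{id\theta}\in Z_s^j$ for all $\theta\in(t/2,\pi-t/2)$. The arcs making up $Z_s^j$ have length $j(\pi-s)$, and therefore
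\[
d(\pi-t)\leq j(\pi-s).
\]
Thus $d\leq j$ if $s=t$, and $d<j$ if $s>t$.

For $j=1$ we also have $E_\alpha F=0$, because $1\notin Z_s^1$. Since $q$ is not constant, \eqref{moments} shows that $F$ is odd. This proves (i).

For $j=2$ and $s\geq t$, we have $e^{i\theta}\notin Z_s^2$ when $\theta$ is close to $t/2$. So $F_1$ vanishes there, and the linear term of $F$ is zero. This proves (ii).
\end{proof}

Next we show that these vectors are cyclic.

\begin{Lemma}\label{cyc}
The orbit of $y$ spans a dense subspace of $\CH_t^\od$. The orbits of $1$ and $y^2$ span a dense subspace of $\C\oplus\CH^\ev_t$.
\end{Lemma}

\begin{proof}
By (P3), it suffices to obtain all odd functions of $y$ in the first case and all even functions of $y$ in the second. Put $v=q(y)\in[0,\kappa]$. Then $y^2=4(\kappa-v)/(4-v)$, so the even functions of $y$ are the functions of $v$.

We have $(U_\alpha^k+U_\alpha^{-k})y=2\cos(k\theta)\,y$. Hence $My$ contains $x^{2j}y$ for all $j\geq0$. It then contains $E_\beta(x^{2j}y)=c_jv^jy$, and these span a dense subspace of the odd functions of $y$.

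For the second assertion, put
\[
F=y^2-E_\alpha y^2=\tfrac12q(x)\cos2\tau .
\]
Then $(U_\alpha^k+U_\alpha^{-k})F=2\cos(2k\theta)F$. So $My^2$ contains
\[
x^{2j}(4-x^2)F=y^2(4x^{2j}-x^{2j+2})-2(\kappa x^{2j}-x^{2j+2}).
\]
Applying $E_\beta$ gives
\[
\frac{4(\kappa-v)(4c_jv^j-c_{j+1}v^{j+1})-2(4-v)(\kappa c_jv^j-c_{j+1}v^{j+1})}{4-v}.
\]
The numerator has degree $j+2$ and leading coefficient $2c_{j+1}$. Since $\kappa\neq4$, the functions $1$ and $y^2$ span the quotients by $4-v$ of the polynomials of degree at most one. We thus obtain $h(v)/(4-v)$ for every polynomial $h$, and these functions are dense in $C[0,\kappa]$.
\end{proof}

\begin{Proposition}\label{torusthm}
The representations $\CH_t^\ev$ and $\CH_t^\od$, for $0<t<\pi$, are irreducible and pairwise inequivalent.
\end{Proposition}

\begin{proof}
By ergodicity and Lemma \ref{rank} with $s=t$, the algebra $M$ contains the rank-one projections onto $y$ and onto $y^2-\E y^2$. Irreducibility follows from Lemmas \ref{crit} and \ref{cyc}.

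An intertwiner respects the projections \eqref{limit}. The $p_s^1$ all vanish on $\CH_t^\ev$, but not on $\CH^\od_t$, so they detect the parity. The angle $t$ is the largest $s$ for which $p_s^1$, respectively $p^2_s$, is non-zero on $\CH_t^\od$, respectively $\CH_t^\ev$.
\end{proof}

\subsection{The four-holed sphere}
We use the notation of \S\ref{models}. The next lemma says that one of the three orbits of curves suffices in (P3).

\begin{Lemma}\label{flip}
Suppose that $a_i\neq\pm a_j$ for $i\in\{1,4\}$ and $j\in\{2,3\}$, and that $(a_1+a_4)(a_2+a_3)\neq0$. Let $\CV$ be the closed invariant subspace generated by the functions of $y$. Then $\CV=L^2(X)$.
\end{Lemma}

\begin{proof}
By hypothesis, none of the numbers
\begin{gather*}
p_y\mp p_z=(a_1\mp a_2)(a_4\mp a_3),\qquad p_y\mp p_x=(a_1\mp a_3)(a_4\mp a_2),\\
p_x+p_z=(a_1+a_4)(a_2+a_3)
\end{gather*}
is zero. Also, $x=\pm2$ would force $a_1=\pm a_2$, and $z=\pm2$ would force $a_1=\pm a_3$. So $x$ and $z$ take their values in a compact subinterval of $(-2,2)$.

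We first show that $x\in\CV$. Let $B\in M'$ be the projection onto $\CV^\perp$. The vector $Bx$ is fixed by $U_\alpha$, so it is a function of $x$. The spectral measure of $x$ for $U_\delta$ is carried by $1$ and the values of $e^{\pm2i\theta_\delta}$. It therefore vanishes on an open arc, and so does that of $Bx$. By Lemma \ref{gap}, applied in the coordinates of $\delta$, the function $Bx$ is a polynomial in $x$.

Now $E_\beta Bx=0$, since $\ran E_\beta\subseteq\CV$. By \eqref{poles} with the variables permuted, $E_\beta x^k$ is a rational function of $y$ with a pole of order exactly $k$ at $y=-2$. Thus $E_\beta$ is injective on polynomials in $x$, and $Bx=0$. The same argument gives $z\in\CV$.

It follows that $\CV$ contains every $w_k$ in \eqref{vieta}. The span of the $w_k$ and the powers of $y$ is stable under multiplication by $y$. Hence $xy^k\in\CV$ for all $k\geq0$. Applying $E_\alpha$ to $y^k$ and $xy^k$, we find that $\CV$ contains
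\[
\frac{h_k(x)}{(4-x^2)^k}\quad\text{and}\quad\frac{x\,h_k(x)}{(4-x^2)^k}\qquad(k\geq0).
\]
Since $h_k(2)$ and $h_k(-2)$ are non-zero, comparison of the poles shows that the $2N+2$ functions with $k\leq N$ are linearly independent. They lie in the space of functions $h(x)/(4-x^2)^N$ with $\deg h\leq2N+1$, so they span it. In particular, $\CV$ contains all polynomials in $1/(2-x)$, and hence all functions of $x$. In the same way it contains all functions of $z$. We conclude by (P3).
\end{proof}

\subsection{A handle in a larger surface}\label{handle}
Let $H\subsetneq S$ be a handle, $\gamma$ a curve in $H$, and $t=\theta_{\partial H}$. By (P1),
\[
\ran E_{\partial H}=\int^\oplus_{(0,\pi)}L^2(X_t)\otimes\CM_t\,dt,
\]
where $\CM_t$ is the $L^2$-space of the character variety of $S\setminus H$. Given the restriction of $\rho$ to $S\setminus H$, the angle $\theta_\gamma$ is uniform on $(t/2,\pi-t/2)$. Let $\Pi_H\in M$ be the conditional expectation onto the functions of that restriction. Put
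\[
\xi_1=f_\gamma,\qquad\xi_2=(1-\Pi_H)f_\gamma^2=f_\gamma^2-\E[f_\gamma^2\mid t].
\]
These restrict to non-zero vectors of $\CH^\od_t$ and $\CH_t^\ev$ for every $t$.

\begin{Lemma}\label{field}
Let $\sigma\in\{\ev,\od\}$. For every bounded measurable field $b_t\in B(\CH_t^\sigma)$, the operator $\int^\oplus b_t\otimes1\,dt$, extended by zero, lies in $M$.

Consequently, suppose that a closed invariant subspace contains $\int^\oplus\eta_t\otimes\zeta_t\,dt$ with $\eta_t\in\CH^\sigma_t$. Then it contains every square integrable $\int^\oplus\eta'_t\otimes\zeta_t\,dt$ such that $\eta_t'\in\CH_t^\sigma$, and $\eta_t'=0$ whenever $\eta_t=0$.
\end{Lemma}

\begin{proof}
Let $N$ be the von Neumann algebra generated by the mapping class group of $H$ on $\int^\oplus L^2(X_t)\,dt$. Let $P^\sigma$ be the projection with fibres $\CH^\sigma_t$. The limit \eqref{limit} defines a projection in $N$; let $z_s^j\in N$ be the join of its countably many conjugates under the group. All these operations are computed fibrewise.

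By Lemma \ref{rank} and Proposition \ref{torusthm},
\[
z_s^1=1_{[s,\pi)}(t)P^\od .
\]
Letting $s\to0$ gives $P^\od\in N$. The projection onto the fibrewise constants is in $N$ by ergodicity, so $P^\ev\in N$. The same two results give
\[
z_s^2P^\ev=1_{[s,\pi)}(t)P^\ev .
\]

Thus $NP^\sigma$ contains the diagonal operators on $\int^\oplus\CH^\sigma_t\,dt$. An operator in its commutant is therefore decomposable, and has scalar fibres by irreducibility. So $NP^\sigma$ consists of all decomposable operators.

The map $\int^\oplus b_t\,dt\mapsto\int^\oplus b_t\otimes1\,dt$ is a normal homomorphism. It sends the unitary of a mapping class of $H$ to its restriction to $\ran E_{\partial H}$, and so it maps $N$ into $M$.

For the last assertion, take $b_t$ of rank one with $b_t\eta_t=\eta_t'$ on the set where $\|\eta'_t\|\leq k\|\eta_t\|$, take $b_t=0$ elsewhere, and let $k\to\infty$.
\end{proof}

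The following lemma gives the rank-one projections on $S$ when $C$ is empty. The induction also needs the case where $C$ is a single curve.

\begin{Lemma}\label{proj}
Let $C$ be a multicurve in the interior of $S\setminus H$, possibly empty. Then $M$ contains the projections onto
\begin{align*}
\CU_1&=\{F\in L^2(X):F=\phi(\theta_C)f_\gamma\text{ for some }\phi\},\\
\CU_2&=\{F\in L^2(X):F=\phi_0(\theta_C)+\phi(\theta_C)f_\gamma^2\text{ for some }\phi_0,\phi\}.
\end{align*}
\end{Lemma}

\begin{proof}
By Lemma \ref{field}, and since $\Pi_H\in M$, the projections onto
\[
\int^\oplus\C f_\gamma\otimes\CM_t\,dt\qquad\text{and}\qquad\int^\oplus\spn\{1,f_\gamma^2\}\otimes\CM_t\,dt
\]
lie in $M$. By (P2), so does the projection onto the functions $\psi(\theta_C,\theta_\gamma)$.

Such a function lies in the first space exactly when, for almost every pair $(\theta_C,t)$, the function $\psi(\theta_C,\cdot)$ is a multiple of $\cos$ on $(t/2,\pi-t/2)$. These intervals are nested, so the multiple does not depend on $t$. The intersection is therefore $\CU_1$. The argument for $\CU_2$ is the same.
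\end{proof}

\section{Irreducibility}\label{irr}

In this section $S$ has positive genus and $u$ is generic. Let $\CK$ be the closed span of $1$, $f_\gamma$ and $f_\gamma^2$, over all non-separating curves $\gamma$. It is invariant under $\Gamma$ and $\Lambda$. We show that $\CK=L^2(X)$, keeping the notation of \S\ref{handle} in the first two lemmas.

\begin{Lemma}\label{onehandle}
Every square integrable function of $\rho|_H$ lies in $\CK$.
\end{Lemma}

\begin{proof}
The vectors $\xi_1,\xi_2$ lie in $\CK$. By Lemma \ref{field}, $\CK$ contains every function of $\rho|_H$ whose conditional mean given $t$ is zero. So a function of $\rho|_H$ in $\CK^\perp$ has the form $\psi(t)$. By (P2) and \eqref{split}, it suffices to show that $\psi(t)=0$.

The vector $\E[\psi(t)\mid\theta_\gamma]$ is again a function of $\rho|_H$ in $\CK^\perp$. It is thus both a function of $\theta_\gamma$ and a function of $t$. As the intervals $(t/2,\pi-t/2)$ are nested, it is constant. It is then zero, because $1\in\CK$.

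The joint density of $(t,\theta_\gamma)$ is proportional to $V_{S\setminus H}(t,u)$ on the set $t<2\min(\theta_\gamma,\pi-\theta_\gamma)$. Hence
\[
\int_0^s\psi(t)V_{S\setminus H}(t,u)\,dt=0\qquad(0<s<\pi).
\]
Differentiating in $s$ shows that $\psi(t)=0$ almost everywhere on $X$.
\end{proof}

Call a curve $e$ \emph{admissible} if either
\begin{enumerate}
\item[(a)] $g\geq2$ and $e$ is non-separating; or
\item[(b)] $g=1$ and $e$ bounds a pair of pants together with two boundary circles of $S$.
\end{enumerate}
Call a function $\phi$ on $[0,\pi]$ even, or odd, if $\phi(\pi-\theta)$ equals $\phi(\theta)$, or $-\phi(\theta)$.

\begin{Lemma}\label{two}
Let $e$ be an admissible curve disjoint from $H$. Then $\phi(\theta_e)f_\gamma^j\in\CK$ for every bounded measurable $\phi$ and $j=0,1,2$.
\end{Lemma}

\begin{proof}
If $e=\partial H$, this is Lemma \ref{onehandle}, so assume $e\neq\partial H$. Cut $S$ along $\partial H$ and $e$, and let $Y$ be the piece adjacent to both. In case (a), the boundary angles of $Y$ are $t,\theta_e,\theta_e,u_1,\dots,u_n$. In case (b), after renumbering, they are $t,\theta_e,u_3,\dots,u_n$, with $n\geq3$. Let $\CU_1,\CU_2$ be as in Lemma \ref{proj} for $C=\{e\}$.

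\smallskip
\emph{Step 1. There is $c>0$ such that}
\begin{equation}\label{lower}
\E[\xi_i^2\mid\theta_e]\geq c\qquad(i=1,2).
\end{equation}
We claim that there is $t_0<\pi$ such that every value taken by $\theta_e$ is taken at a point with $t\leq t_0$. If $n=0$, use representations that are trivial on $\pi_1(H)$, and take $t_0=0$.

If $n\geq1$, choose standard free generators of $\pi_1(S\setminus H)$ such that $\partial H=WB$, where the generator $B$ is the $n$-th boundary circle, and $W$ and $e$ are words in the other generators. By conjugating $\rho(B)$ we can make the angle of $\rho(WB)$ equal to the distance between $u_n$ and the angle of $\rho(W)$. This is at most $t_0=\max(u_n,\pi-u_n)$. The new representation extends over $H$, since every element of $\SU(2)$ is a commutator. This proves the claim.

Take a pants decomposition $\CP$ containing $\partial H$ and $e$. Given $\theta_e$, the vector $\theta_\CP$ is uniform on a convex set of dimension less than $|\CP|$, which contains a point with $t\leq t_0$. The homothety of ratio $1/2$ about that point maps the set into its part where $t\leq t_1=(t_0+\pi)/2$. So the conditional probability of $t\leq t_1$ is at least $2^{-|\CP|}$. Finally, $\E[\xi_i^2\mid t,\theta_e]$ depends only on $t$ and is bounded below on $(0,t_1]$. This gives \eqref{lower}.

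\smallskip
\emph{Step 2. Suppose that $\phi(\theta_e)\in L^2(X)$ and $\E[\phi(\theta_e)\mid t]=0$. In case \textup{(a)}, suppose also that $\phi$ is even. Then $\phi(\theta_e)=0$.}

By (P1), the joint density of $(t,\theta_e)$ is proportional to $(\pi-t)\,V_Y\,\omega(\theta_e)$. Here $\omega=1$ in case (a). In case (b), $\omega$ is the indicator of the interval allowed by the pair of pants. Integrate $\phi(\theta_e)$ against the bounded function $\sin(kt)/(\pi-t)$ and use \eqref{witten}. Since no $\sin ku_i$ vanishes, we obtain for all $k\geq1$
\begin{align*}
\int_0^\pi\phi(\theta)\sin^2k\theta\,d\theta&=0\quad\text{in case (a)},\\
\int_0^\pi\phi(\theta)\omega(\theta)\sin k\theta\,d\theta&=0\quad\text{in case (b)}.
\end{align*}
The same computation with $|\phi|$ and $k=1$ shows that $\phi\sin^2\theta$, respectively $\phi\,\omega\sin\theta$, is integrable. The functions $\sin k\theta/\sin\theta$ span all polynomials in $\cos\theta$, and their squares span all even polynomials in $\cos\theta$. The assertion follows.

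\smallskip
\emph{Step 3. Case \textup{(b)}, and case \textup{(a)} with $\phi$ even.}

In case (a), choose a handle $H'$ containing $e$ and disjoint from $H$. Intersection with a curve of $H'$ meeting $e$ once defines $\varepsilon\in\Lambda$. It replaces $\theta_e$ by $\pi-\theta_e$ and fixes $\rho|_H$. Since $\varepsilon$ preserves $\CK$, $\CU_1$ and $\CU_2$, even and odd coefficients can be treated separately in \eqref{split}.

Let $F\in\CU_i\cap\CK^\perp$, with even coefficients in case (a). Then
\[
(1-\Pi_H)F=\phi(\theta_e)\xi_i\in\CK^\perp,
\]
and $\phi(\theta_e)\in L^2(X)$ by \eqref{lower}. By Lemma \ref{onehandle}, this vector is orthogonal to $\psi(t)\xi_i$ for every bounded $\psi$. Hence
\[
\E[\phi(\theta_e)\mid t]\;\E[\xi_i^2\mid t]=0,
\]
and $\phi(\theta_e)=0$ by Step 2.

For $i=2$ this leaves $F=\phi_0(\theta_e)$. It is orthogonal to all functions of $t$ by Lemma \ref{onehandle}, so it too vanishes by Step 2. Lemma \ref{proj} and \eqref{split} now give the assertion in these cases.

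\smallskip
\emph{Step 4. Case \textup{(a)} with $\phi$ odd.}

Step 3, with $(H,\gamma)$ and $(H',e)$ exchanged, shows that $f_ef_\gamma^j\in\CK$ for $j=0,2$. Lemma \ref{field} for $H'$ then gives $\phi(\theta_e)f_\gamma^j\in\CK$ for these $j$.

For $j=1$, it suffices by \eqref{split} to rule out a non-zero vector $\phi(\theta_e)f_\gamma\in\CK^\perp$ with $\phi$ odd. Suppose that there is one, and put $t'=\theta_{\partial H'}$. The function $\phi(\theta_e)$ is non-zero on $X_{t'}$ for all small $t'$. The odd function
\[
\phi_\epsilon=1_{(0,\epsilon)}-1_{(\pi-\epsilon,\pi)}
\]
vanishes on $X_{t'}$ when $t'\geq2\epsilon$. So Lemma \ref{field} for $H'$ gives $\phi_\epsilon(\theta_e)f_\gamma\in\CK^\perp$ for small $\epsilon$.

Let $\delta$ bound a pair of pants together with $e$ and $\gamma$. Since $S\setminus(e\cup\gamma)$ is connected, $\delta$ is non-separating, and so $f_\delta\in\CK$. Where $\phi_\epsilon(\theta_e)=\pm1$, we have $\|\rho(e)\mp1\|\leq\epsilon$, and hence $|f_\delta\mp f_\gamma|\leq2\epsilon$. Using \eqref{lower},
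\[
0=\E\big[\phi_\epsilon(\theta_e)f_\gamma f_\delta\big]\geq\E\big[|\phi_\epsilon(\theta_e)|(f_\gamma^2-4\epsilon)\big]\geq(c-4\epsilon)\,\E|\phi_\epsilon(\theta_e)| .
\]
The surface $S\setminus e$ has positive genus, so $\theta_e$ has a positive density on $(0,\pi)$ by (P1) and (P4). The right-hand side is therefore positive for small $\epsilon$, a contradiction.
\end{proof}

We can now prove part (2) of the main theorem.

\begin{Theorem}\label{dense}
If $S$ has positive genus and $u$ is generic, then $\CK=L^2(X)$.
\end{Theorem}

\begin{proof}
We argue by induction on $3g-3+n$. The first case is the one-holed torus, which is Lemma \ref{cyc}. Let $S$ be any other surface of positive genus.

We first show that the spaces $\ran E_e$, with $e$ admissible, span a dense subspace. By (P3), it is enough to show that their closed span contains $\ran E_\CP$ for every pants decomposition $\CP$. This is clear if $\CP$ contains an admissible curve. That is always so when $g\geq2$. When $g=1$, it is so if $\CP$ contains a separating curve: take an innermost curve on its planar side.

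In the remaining case, $g=1$ and all curves of $\CP$ are non-separating. The $n\geq2$ pairs of pants then form a cycle, each containing one boundary circle of $S$. Fix $\alpha\in\CP$. Cutting along $\CP\setminus\{\alpha\}$ leaves one four-holed sphere, and otherwise pairs of pants. Number the boundary of this sphere so that $a_2,a_3$ belong to boundary circles of $S$ and $a_1,a_4$ to curves of $\CP$; if $n=2$, then $a_1=a_4$.

Since $u$ is generic, $a_2+a_3\neq0$. So the hypotheses of Lemma \ref{flip} hold for almost every value of $\theta_{\CP\setminus\{\alpha\}}$. Apply that lemma in each fibre of (P1). It shows that $\ran E_{\CP\setminus\{\alpha\}}$ is the closed span of products of a function of $\theta_{\CP\setminus\{\alpha\}}$ and a function of $\theta_e$, where $e$ is a curve of the four-holed sphere enclosing the two boundary circles of $S$. Such a curve is admissible, and the product lies in $\ran E_e$. As $\ran E_\CP\subseteq\ran E_{\CP\setminus\{\alpha\}}$, the claim follows.

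It remains to show that $\ran E_e\subseteq\CK$ for $e$ admissible. Let $S'$ be the piece of positive genus obtained by cutting along $e$. Its boundary angles are generic for all but countably many values of $\theta_e$. Apply the induction hypothesis to $S'$ in each fibre of (P1). It shows that $\ran E_e$ is the closed span of the functions $\phi(\theta_e)f_\gamma^j$, with $\phi$ bounded, $j\leq2$, and $\gamma$ non-separating in $S'$. Each such $\gamma$ lies in a handle of $S'$, so these functions are in $\CK$ by Lemma \ref{two}.
\end{proof}

\begin{Theorem}\label{main}
Let $S$ have positive genus. Suppose that $u$ is generic, or that $S$ is the one-holed torus. Then $\C$, $\CH^\ev$ and $\CH^\od$ are irreducible and pairwise inequivalent. Equivalently,
\[
M=\C\oplus B(\CH^\ev)\oplus B(\CH^\od).
\]
\end{Theorem}

\begin{proof}
The one-holed torus is covered by Proposition \ref{torusthm}. Otherwise, fix a non-separating curve $\gamma$ and a handle containing it. By ergodicity and Lemma \ref{proj} with $C$ empty, $M$ contains the rank-one projections onto
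\[
1,\qquad f_\gamma^2-\E f_\gamma^2,\qquad f_\gamma .
\]
These vectors lie in $\C$, $\CH^\ev$ and $\CH^\od$ respectively. By Theorem \ref{dense}, their orbits together span a dense subspace of $L^2(X)$. So each is cyclic for its summand, and Lemma \ref{crit} applies.
\end{proof}

\begin{Remark}
We add three comments.
\begin{enumerate}
\item For closed $S$, the quotient $X/\Lambda$ is the component of the $\mathrm{SO}(3)$-character variety formed by the liftable representations. Theorem \ref{main} says that $\Gamma$ acts irreducibly on its functions of mean zero.
\item The theorem fails for the closed torus, which corresponds to $t=0$. There $L^2(X)\cong\ell^2(\Z^2/\pm1)$, and the non-zero orbits of $\mathrm{SL}_2(\Z)$ give infinitely many copies of one representation. In Lemma \ref{cyc}, this is the excluded value $\kappa=4$.
\item We do not treat surfaces of genus zero, non-generic boundary angles beyond the one-holed torus, or groups of higher rank. In higher rank, (P3) has no analogue in terms of multicurves, so Goldman's problem needs a further idea there.
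\end{enumerate}
\end{Remark}

\section{Revisiting Ergodicity}\label{dyn}

Knowing the commutant determines the self-joinings and the factors of the action. Normalize $\mu$ to be a probability measure. A \emph{self-joining} is a $\Gamma$-invariant probability measure on $X\times X$ with both marginals equal to $\mu$. For $\varepsilon\in\Lambda$, let $\mu_\varepsilon$ be the image of $\mu$ under $\rho\mapsto(\rho,\varepsilon\rho)$.

\begin{Theorem}
Under the hypotheses of Theorem \ref{main}, the self-joinings are the convex combinations of
\[
\mu\otimes\mu,\qquad\mu_1,\qquad\frac1{|\Lambda|-1}\sum_{\varepsilon\neq1}\mu_\varepsilon .
\]
The only $\Gamma$-invariant $\sigma$-algebras, up to null sets, are the trivial one, the full one, and that of the $\Lambda$-invariant sets.
\end{Theorem}

\begin{proof}
A self-joining $\nu$ is determined by the contraction $J\in M'$ with $\langle F,JF'\rangle=\int\overline F\otimes F'\,d\nu$. On the summands $\C$, $\CH^\ev$, $\CH^\od$, the operators of the three listed joinings act by the scalars
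\[
(1,0,0),\qquad(1,1,1),\qquad\big(1,1,-(|\Lambda|-1)^{-1}\big).
\]
By Theorem \ref{main}, they span $M'$. So $\nu$ is a linear combination of the three measures.

The measure $\mu$ has no atoms. Also, each $\varepsilon\neq1$ changes the sign of some $f_\gamma$, which is non-zero almost everywhere. The three measures are therefore mutually singular, and the combination must be convex.

An invariant $\sigma$-algebra gives an invariant subspace of $L^2(X)$ containing $\C$, and there are four such subspaces. The subspace $\C\oplus\CH^\od$ does not come from a $\sigma$-algebra, since it contains the bounded function $f_\gamma$, for $\gamma$ non-separating, but not $f_\gamma^2$. The other three give the stated $\sigma$-algebras.
\end{proof}

\end{document}
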